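\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fS}{\mathfrak{S}}
\allowdisplaybreaks

\begin{document}

\title[A prime and a number with exactly seven prime factors]{On the sum of a prime and a number with exactly seven prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large even integer is the sum of a prime and a product of exactly seven distinct primes. The same holds with any fixed $k\geq 7$ in place of seven, and the number of representations has the conjectured order of magnitude. This breaks the parity barrier in the problem of R\'enyi and Chen. The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions.
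\end{abstract}

\maketitle

\section{Introduction}
The first approximation to Goldbach's conjecture in which one summand is prime was found by R\'enyi \cite{Renyi} in 1948. We write $\Omega(m)$ for the number of prime factors of $m$, counted with multiplicity.

\begin{theorem}[R\'enyi]
For some absolute constant $K$, each even $N\geq4$ has the form $p+m$ with $p$ prime and $\Omega(m)\leq K$.
\end{theorem}

Chen \cite{Chen} obtained $K=2$ for large $N$. For all $N\geq4$, Johnston and Starichkova \cite{JS} obtained $K=395$, and $K=31$ under the Generalised Riemann Hypothesis (GRH). Using Alp\"oge's announced proof of GRH \cite{Alpoge}, Li and Shen \cite{LS} have now reached $K=2$ for all $N\geq 4$. The smaller factor in Chen's theorem can also be restricted in size \cite{LL,GLLSY}.

All of these results bound $\Omega(N-p)$ from above, and none of them names a value which it must take. Goldbach's conjecture says that it takes the value $1$. The parity barrier, which prevents sieve methods from proving this, applies equally to any other fixed value. Put
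\begin{equation*}
r_k(N)=\#\{p<N:\Omega(N-p)=k\},\qquad
H_k(N)=\fS(N)\frac{N}{\log^2N}\frac{(\log\log N)^{k-1}}{(k-1)!},
\end{equation*}
where
\begin{equation*}
\fS(N)=\prod_{p\mid N}\frac{p}{p-1}\prod_{p\nmid N}\left(1-\frac{1}{(p-1)^2}\right).
\end{equation*}
The Hardy--Littlewood heuristic predicts that $r_k(N)\sim H_k(N)$ for fixed $k$ and even $N$. We know of no result in the literature which gives $r_k(N)>0$ for a fixed $k$ and all large even $N$. We prove this for every $k\geq7$.

\begin{theorem}\label{mainthm}
Let $k\geq7$ be fixed. Every sufficiently large even integer is the sum of a prime and a product of exactly $k$ distinct primes. If $k\geq8$, so is every sufficiently large odd integer.
\end{theorem}

We also obtain the predicted number of representations up to a constant factor, which tends to $1$ exponentially fast with $k$.

\begin{theorem}\label{countthm}
There are an absolute constant $C$ and positive numbers $\delta_7,\delta_8,\ldots$, with $0\leq 1-\delta_k\leq6(0.999)^{k-1}$, such that for each fixed $k\geq7$,
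\begin{equation*}
\delta_k+o(1)\leq\frac{r_k(N)}{H_k(N)}\leq1+C(1-\delta_k)+o(1)
\end{equation*}
as $N\to\infty$ through even values.
\end{theorem}

Since the upper bound sieve gives $r_k(N)\ll_kH_k(N)$ for all $k\geq 1$, the number of representations in R\'enyi's theorem has order exactly $H_K(N)$ for every $K\geq7$. The lower bound given by sieve methods is smaller by a factor $\log\log N$ (see Kan \cite{Kan}). We do not reach $k\leq6$, and we do not compute how large $N$ must be.

The only non-classical result we quote is OpenAI's theorem \cite{QRH} that Dirichlet $L$-functions have no zeros with real part greater than $7/8$. This is much weaker than GRH.

Our method builds on OpenAI's work on the factorisation of $p-1$. It is shown in \cite{Parity} that $\mu(p-1)=1$ infinitely often, and in \cite{PD} that the large prime factors of $p-1$ obey the Poisson--Dirichlet law; see \cite{Walsh,Shifted} for later related work. The paper \cite{PD} proves a Type~II estimate for $mn-1=ah$, where $a$ is a product of an unspecified large number of small primes. From it we take the reduction to a determinant equation, the padding of that equation by further primes, the removal of major arcs from the kernel, and the model of random lines. The states in Section \ref{sectmodel} play the role of the memory in \cite{PD}. These ideas descend from the divisibility graphs of Tao \cite{Tao}, Helfgott and Radziwi\l\l{} \cite{HelRad} and Pilatte \cite{Pilatte}. The padded matrix also resembles the Kikuchi matrices of \cite{WEM}, and we normalise it by degrees as in \cite{HKM}. We use no theorem from these papers.

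Three things are different here. First, the shift is as large as the variables, which leads us to lattices of covolume $N$ and characters to moduli divisible by $N$. Secondly, we bound the padded matrix by a constant times the square root of its degree, and we allow almost $\log N$ padding primes. This rests on a count of integer points on a quadric (Lemma \ref{quadlem}). Thirdly, we freeze the shorter variable of the bilinear form and draw all randomness from the longer one. The sparsity of the shorter variable then lowers the degree. Together, the last two points allow $a$ to have only six prime factors.

Section \ref{sectnot} fixes notation and Section \ref{sectpre} collects some lemmas. In Section \ref{sectmodel} we bound the padded matrix in a random model. Section \ref{sectbil} converts this into a bilinear estimate, from which Theorems \ref{mainthm} and \ref{countthm} are deduced in Section \ref{sectmain}. Section \ref{sectimp} discusses what would be needed to go further.

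\section{Notation and setup}\label{sectnot}
Throughout, $N$ is a large integer, $L=\log N$ and $\eta=1/1000$. The letter $p$, with or without decorations, denotes a prime, and $e(\theta)=e^{2\pi i\theta}$. We write $O(L^{-\infty})$ for a quantity which is $O_A(L^{-A})$ for every $A$. A vector of a lattice is \emph{primitive} if it is not a proper multiple of another vector of that lattice.

\subsection{List of definitions}
We use the parameters
\begin{equation*}
z=\exp(L^{1-\eta}),\quad Z=L^{1-3\eta},\quad R=\lfloor L^{1-20\eta}\rfloor,\quad J=\lfloor L^{1-30\eta}\rfloor,\quad Q=L^7.
\end{equation*}
Let $P(z)=\prod_{p<z}p$, and let $\rho$ be the indicator function of the positive integers coprime to $NP(z)$. Define six disjoint intervals by
\begin{equation*}
I_0=\big(\exp(L^{7\eta}),\exp(L^{8\eta})\big],\qquad I_i=\big(\exp(L^{i\eta}),\exp(L^{(i+1)\eta})\big]\quad(1\leq i\leq5).
\end{equation*}
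A \emph{box} is a tuple $(P_0,\ldots,P_5)$ of powers of two with $(P_i,2P_i]\subset I_i$. There are $O(L^{28\eta})$ boxes, and all estimates are uniform in the box. Given a box, we set
\begin{align*}
&\cP_i=\{p\in(P_i,2P_i]:p\nmid N\},\qquad \cP=\cP_0\cup\cdots\cup\cP_5,\qquad Y=P_0P_1\cdots P_5,\\
&\cA_j=\{\text{square-free products of exactly $j$ primes from each $\cP_i$}\},\qquad\cA=\cA_1.
\end{align*}
Thus $\cA\subset(Y,64Y]$ and $\log Y\ll L^{8\eta}$. We call the primes in $\cP_0$ \emph{large}, and the other primes in $\cP$ \emph{small}. A large prime has size $Y^{1+o(1)}$, while $L$ and the small primes have size $Y^{o(1)}$. Also, $1/p=O(L^{-\infty})$ for every $p\in\cP$.

Let $\mathfrak M$ be the set of $\theta\in\R/\Z$ within $Q/Y$ of a fraction with denominator at most $Q$, and let $\mathfrak m$ be its complement. For $t\in\Z$ put
\begin{equation}\label{kappaeq}
\kappa(t)=\int_{\mathfrak m}e(\theta t)\,\mathrm{d}\theta=1_{t=0}+O(Q^3/Y).
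\end{equation}
This function is real and even, and $|\kappa|\leq1$.

\section{Some preliminary results}\label{sectpre}
We use the Bombieri--Vinogradov theorem, the fundamental lemma of the sieve and the upper bound sieve in their standard forms \cite{HR,IK}. We also need the following.

\begin{theorem}[{\cite[Theorem 1.1]{QRH}}]\label{qrhthm}
No Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$.
\end{theorem}

Let $\chi$ be a character modulo $q$ and let $y\geq1$. By the explicit formula, and by Perron's formula with Littlewood's bound for $1/L(s,\chi)$, Theorem \ref{qrhthm} gives
\begin{equation}\label{qrheq}
\sum_{p\leq y}\chi(p)\ll y^{9/10}\log^2q\quad(\chi\neq\chi_0),\qquad\sum_{n\leq y}\mu(n)\chi(n)\ll qy^{9/10}.
\end{equation}

\begin{lemma}\label{mulem}
If $\chi$ has modulus at most $Q$ and $y\geq1$, then
\begin{equation*}
\sum_{n\leq y}\mu(n)\rho(n)\chi(n)\ll L^{10}y^{1-1/\log z}.
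\end{equation*}
In particular the sum is $O(yL^{-\infty})$ for $y\geq N^{1/4}$.
\end{lemma}
\begin{proof}
The function $\mu\rho$ is the Dirichlet convolution of $\mu$ with the indicator function of the integers composed of primes dividing $NP(z)$. With $\sigma=1-1/\log z$, \eqref{qrheq} shows that the sum is $\ll Qy^\sigma\prod_{p\mid NP(z)}(1-p^{-\sigma})^{-1}$. Since $p^{-\sigma}\leq e/\min(p,z)$, the product is $O(L^3)$.
\end{proof}

We next record some standard geometry of numbers.

\begin{lemma}\label{latlem}
Let $\|\cdot\|$ be a norm on $\R^2$ whose unit ball has area $V$. Let $\Lambda$ be a lattice with covolume $c$ and successive minima $\lambda_1\leq\lambda_2$. Then $\lambda_1\lambda_2\asymp c/V$, there is a basis with norms $\lambda_1,\lambda_2$, and the coordinates of $u$ in this basis are $O(\|u\|/\lambda_1)$ and $O(\|u\|/\lambda_2)$. The ball of radius $r$ contains $O(1+r/\lambda_1+r^2V/c)$ vectors of $\Lambda$, of which $O(1+r^2V/c)$ are primitive.
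\end{lemma}
\begin{proof}
The first two assertions are Minkowski's second theorem and Gauss reduction. The third follows from $|\det(u,u')|\leq V\|u\|\|u'\|$, and it implies the first count. If $r<\lambda_2$, the ball contains at most two primitive vectors. If $r\geq\lambda_2$, then $r/\lambda_1\ll r^2V/c$.
\end{proof}

The next lemma saves a power over the trivial bound $Y^{1+o(1)}$. Its proof is an elementary instance of the determinant method of Bombieri and Pila \cite{BP}.

\begin{lemma}\label{quadlem}
Let $\|\cdot\|$ be a norm on $\R^2$ whose unit ball has area $Y^{2+o(1)}$. Let $\Gamma\subset\Z^2$ be a sublattice of prime index $p=Y^{1+o(1)}$. Let $\Lambda\subset\Z^2$ be a sublattice whose index is $Y^{1+o(1)}$ and is divisible by a prime $p'=Y^{1+o(1)}$, and suppose that $\lambda_1(\Lambda)\geq Y^{-0.51+o(1)}$. Let $u^*\in\mathbb{Q}^2$ have denominator $O(Y)$, and let $n\neq0$ be real.

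Then there are at most $Y^{0.95+o(1)}$ vectors $w\in\Lambda\setminus\Gamma$, primitive in $\Z^2$ and of norm $O(1)$, such that
\begin{equation*}
\det(w,u)=n\quad\text{for some $u\in u^*+\Gamma$ of norm $O(1)$.}
\end{equation*}
\end{lemma}
\begin{proof}
We may assume that there is a solution, so that $\Lambda\cap\Gamma$ and $\Lambda\cap p'\Z^2$ are proper subgroups of $\Lambda$. Let $\omega_1,\omega_2$ be the basis of $\Lambda$ from Lemma \ref{latlem}. A proper subgroup contains at most one of $\omega_1$, $\omega_2$, $\omega_1+\omega_2$. So one of these vectors, say $\omega$, lies in neither $\Gamma$ nor $p'\Z^2$. We have
\begin{equation*}
Y^{-0.51+o(1)}\leq\|\omega\|\leq Y^{-0.49+o(1)}.
\end{equation*}
Write $\omega=g\omega^*$ with $\omega^*$ primitive in $\Z^2$. Then $g$ divides the index of $\Lambda$ and $p'\nmid g$, so $g=Y^{o(1)}$. Since $\Gamma\cap\R\omega=\Z p\omega^*$,
\begin{equation}\label{longeq}
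\text{every non-zero vector of $\Gamma\cap\R\omega$ has norm at least $Y^{0.49+o(1)}$.}
\end{equation}
In particular, at most one admissible $u$ lies on $\R\omega$. It confines $w$ to a line, and so accounts for at most $Y^{0.51+o(1)}$ solutions. We discard them.

Split $\Lambda$ into lines parallel to $\omega$. They are labelled by $G=\det(w,\omega)$, which is a multiple of the index of $\Lambda$. At most $Y^{1+o(1)}\|\omega\|$ lines are relevant, each with $O(1/\|\omega\|)$ relevant points. The lines with $|G|\leq Y^{1.4}$ contain at most $Y^{0.91+o(1)}$ such points, and we discard these too. Cut the other lines into segments of $\sigma=\lfloor Y^{0.05}\rfloor$ consecutive points. There are at most $Y^{0.95+o(1)}$ segments, so it suffices to show that each contains at most $Y^{o(1)}$ solutions.

Let $w_0$ be a solution in a given segment. Write the solutions there as $w_0+s\omega$, with $|s|\leq\sigma$, and choose a corresponding vector $u_s$ for each. In the coordinates $u\mapsto(\det(\omega,u),\det(w_0,u))$, the lattice $\Gamma$ has covolume $p|G|$ and
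\begin{equation*}
u_s=(A_s,\,n-sA_s),\qquad 0<|A_s|\leq Y^{1.51+o(1)}.
\end{equation*}
As $w_0$ is primitive and $\Gamma+\Z w_0=\Z^2$, some $\gamma\in\Gamma$ has second coordinate $1$. Take any five solutions. The five vectors $(1,s,u_s-u^*,s(u_s-u^*))$ and the vector $(0,0,\gamma,0)$ lie in $\Z^2\oplus\Gamma\oplus\Gamma$. Their determinant is therefore an integer multiple of $(pG)^2\geq Y^{4.8+o(1)}$. Column operations first remove $u^*$, and then turn the column $n-sA_s$ into $(0,0,0,0,0,1)$. So, up to sign, this is the $5\times5$ determinant with rows
\begin{equation}\label{rowseq}
(1,\ s,\ A_s,\ sA_s,\ s^2A_s).
\end{equation}
That determinant is at most $\sigma^4Y^{4.53+o(1)}\leq Y^{4.73+o(1)}$ in absolute value, so it vanishes.

The vectors \eqref{rowseq} from the whole segment thus satisfy a common linear relation. By Cramer's rule it has integer coefficients of size $Y^{O(1)}$. Hence, apart from at most two values of $s$, the number $A_s$ is a fixed rational function of $s$, with numerator of degree at most one and denominator of degree at most two.

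Suppose that this function is not a polynomial. Multiply it by the denominator of $u^*$, and write the result as $g_1/g_2$ with coprime integer polynomials of height $Y^{O(1)}$. Its values at the solutions are integers, so $g_2(s)$ divides the non-zero resultant of $g_1$ and $g_2$. The divisor bound leaves $Y^{o(1)}$ values of $s$.

Suppose instead that $A_s=c_1s+c_0$ at three solutions $s_1,s_2,s_3$. Take non-zero integers $k_i\ll\sigma$ with $\sum k_i=\sum k_is_i=0$. Then $\sum k_iu_{s_i}$ lies in $\Gamma\cap\R\omega$ and has norm $O(\sigma)$, so it vanishes by \eqref{longeq}. Its second coordinate is $-c_1\sum k_is_i^2$, whence $c_1=0$. Now \eqref{longeq} gives $u_{s_1}=u_{s_2}$, so $c_0=0$. This contradicts $A_s\neq0$.
\end{proof}

\section{The random model}\label{sectmodel}
In this section we fix $M,S\geq1$ with $NL^{-20}\leq MS\leq N$, and $x,y\in\Z^2$ with $\det(x,y)=N$.

\subsection{The padded matrix}
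For $B\in\cA_J$ define a norm on $\R^2$ by
\begin{equation*}
\|u\|_B=\max\left(\frac{|x\cdot u|}{BS},\frac{|y\cdot u|}{M}\right).
\end{equation*}
Its unit ball has area $4BMS/N$, which lies between $BL^{-20}$ and $4B$. A \emph{vertex} is a pair $(v,B)$ with $B\in\cA_J$, $v\in\Z^2$ primitive, and
\begin{equation*}
BS<x\cdot v\leq2BS,\qquad M<y\cdot v\leq2M,\qquad\rho(y\cdot v)=1.
\end{equation*}
Let $\cV$ be the set of vertices. The lattice $\Lambda(v,D)=\{u\in\Z^2:D\mid\det(v,u)\}$ has covolume $D$. We call $(v,B)$ \emph{good} if $\lambda_1(\Lambda(v,B/p))\geq Y^{-0.51}$ in the norm $\|\cdot\|_B$ for every large prime $p\mid B$, and \emph{bad} otherwise. If $(v,B)$ is good and $b\in\cA$ divides $B$, then multiplying by the small primes of $b$ shows that
\begin{equation}\label{goodeq}
\lambda_1(\Lambda(v,B/b))\geq Y^{-0.51+o(1)}.
\end{equation}

There is a \emph{step} from a vertex $(v,B)$ to a vertex $(w,B')$ if
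\begin{equation*}
B=Db,\qquad B'=Da,\qquad D\mid\det(v,w)
\end{equation*}
for some $D\in\cA_{J-1}$ and coprime $a,b\in\cA$. We say that the step \emph{removes} $b$ and \emph{adds} $a$, and we keep these letters for this purpose. For any step, $\|w\|_B\ll1$ and $\det(v,w)/D\ll Y$. Also, $v$ and $\det(v,w)$ determine $w$, because $y\cdot v$ and $y\cdot w$ both lie in $(M,2M]$. The step is \emph{exact} if $\det(v,w)=B-B'$.

Let $\deg(v,B)$ be the sum of $1/a$ over the exact steps from $(v,B)$, and put
\begin{equation*}
d_0=\frac{J^6}{Z},\qquad W(v,B)=\left(1+\frac{\deg(v,B)}{d_0}+Y^{1/100}1_{(v,B)\text{ bad}}\right)^{-1/2}.
\end{equation*}
Let $H$ be the real symmetric matrix on $\cV$ whose entry for a step is
\begin{equation*}
W(v,B)W(w,B')\,\kappa\!\left(\frac{\det(v,w)}{D}-b+a\right),
\end{equation*}
and whose other entries are zero.

A \emph{line modulo $p$} is a one-dimensional subspace of $\mathbb{F}_p^2$. Given a line $\xi_p$ for each $p\in\cP$, call $(v,B)$ \emph{active} if $v$ lies on $\xi_p$ for all $p\mid B$. Let $H_\xi$ be obtained from $H$ by setting the inactive rows and columns to zero.

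\begin{proposition}\label{modelprop}
Choose the $\xi_p$ independently, each uniformly among the $p$ lines other than $y\cdot u\equiv0\pmod p$. Then, for an absolute constant $C_0\geq1$,
\begin{equation*}
\E\tr H_\xi^{2R}\leq|\cV|\big(C_0\sqrt{d_0}\big)^{2R}.
\end{equation*}
\end{proposition}

\subsection{Counting exact steps}

\begin{lemma}\label{steplem}
Let $(v,B)$ be a good vertex.
\begin{enumerate}
\item[(a)] Fix $b$, a product $a^*$ of between one and five primes from different sets $\cP_i$, and a line modulo each of these primes. There are $O(YL^{-\infty}/a^*)$ exact steps from $(v,B)$ which remove $b$, add a multiple of $a^*$, and end on these lines.
\item[(b)] Fix a large prime $p$ and a line modulo $p$. At most $J$ exact steps from $(v,B)$ add a multiple of $p$ and end on this line.
\item[(c)] Fix $b,\tilde b\in\cA$ and a line modulo the large prime $p$ of $\tilde b$. There are at most $Y^{0.95+o(1)}$ paths $(v,B)\to(w,B')\to(\tilde v,\tilde B)\neq(v,B)$ of two exact steps, of which the first removes $b$ and the second adds $\tilde b$ and ends on this line.
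\end{enumerate}
\end{lemma}
\begin{proof}
If an exact step adds a multiple of $p$, then $\det(v,w)\equiv B\not\equiv0\pmod p$. So the line of $w$ modulo $p$ determines $w$ modulo $p$.

(a) Put $D=B/b$. Each step is determined by its endpoint $w$, and any two endpoints satisfy $(w-w')/a^*\in\Lambda(v,D)$. By Lemma \ref{latlem} and \eqref{goodeq}, their number is
\begin{equation*}
\ll1+Y^{0.51+o(1)}/a^*+Y/(a^*)^2.
\end{equation*}
This suffices, since $1/a^*$ and $a^*/Y$ are both $O(L^{-\infty})$.

(b) Suppose that two such steps, ending at $w$ and $w'$, remove the same large prime $p'$. Let $c=Y^{o(1)}$ be the product of the small primes which they remove. Then $c(w-w')/p$ lies in $\Lambda(v,B/p')$ and has norm at most $Y^{-1+o(1)}$. Hence $w=w'$, and the steps coincide. There are $J$ choices for $p'$.

(c) Let the second step remove $\tilde a$, and put $D=B/b$ and $D_0=D/\gcd(D,\tilde a)$. As $D_0$ is retained in both steps, $w$ and $\tilde v$ lie in $\Lambda(v,D_0)$. We have $p\nmid D$. So the vectors of $\Lambda(v,D_0)$ on the given line form a sublattice $\Gamma$ of index $p$. It contains $\tilde v$ but not $w$, since $p\nmid\det(w,\tilde v)=B'-\tilde B$.

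Suppose first that $a$ and $\tilde a$ have the same large prime. Fix their small primes, in $Y^{o(1)}$ ways. This fixes $\tilde B$ and $\Gamma$. Here $\Gamma$ has covolume $BY^{o(1)}$, so Lemma \ref{latlem} leaves $Y^{o(1)}$ choices for the primitive vector $\tilde v$. The two exact steps give
\begin{equation*}
\det(v-\tilde v,w)=B-\tilde B.
\end{equation*}
Since $(\tilde v,\tilde B)\neq(v,B)$, this is either impossible or confines $w$ to a line. By \eqref{goodeq} there are at most $Y^{0.51+o(1)}$ choices for $w$.

Otherwise the large prime $p'$ of $\tilde a$ divides $D$. Then there are only $Y^{o(1)}$ choices for $\tilde a$, and we fix one. With $\tau=1-\tilde b/\tilde a\neq0$, the two exact steps give $\det(w,v)=B'-B$ and $\det(w,\tilde v)=\tau B'$. Hence
\begin{equation*}
\det(w,\tilde v-\tau v)=\tau B.
\end{equation*}
Now $B/D_0=Y^{2+o(1)}$, and $\Lambda(v,D)$ has index $\gcd(D,\tilde a)=p'Y^{o(1)}$ in $\Lambda(v,D_0)$. We identify $\Lambda(v,D_0)$ with $\Z^2$ and apply Lemma \ref{quadlem} with $\Lambda=\Lambda(v,D)$ and $u^*=-\tau v$. It leaves at most $Y^{0.95+o(1)}$ choices for $w$. In both cases $w$ and the fixed data determine the path.
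\end{proof}

\subsection{Proof of Proposition \ref{modelprop}}
Let $\mathcal H_r$ be the space of random vectors on $\cV$ with entries
\begin{equation*}
1_{(v,B)\text{ active}}\ \Phi(v,B;\xi),
\end{equation*}
where $\Phi(v,B;\cdot)$ is a sum of functions each depending on at most $r$ of the lines $\xi_p$ with $p\nmid B$. A vertex is active with probability $1/B$, so the mean square norm is $\|\Phi\|^2=\sum_{(v,B)}B^{-1}\E\,\Phi(v,B;\xi)^2$.

A step introduces only six new primes, so $H_\xi$ maps $\mathcal H_r$ into $\mathcal H_{r+6}$. We shall prove that
\begin{equation}\label{onestepeq}
|\E\langle\Phi,H_\xi\Psi\rangle|\leq C_0\sqrt{d_0}\quad\text{for all $\Phi,\Psi\in\mathcal H_{6R}$ of norm $1$.}
\end{equation}
This gives $\|H_\xi\Psi\|\leq C_0\sqrt{d_0}\|\Psi\|$ on $\mathcal H_{6R-6}$. Applying it $R$ times to each coordinate vector in $\mathcal H_0$, and summing the squared norms, proves the proposition.

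We use the Hoeffding decomposition $\Phi(v,B;\xi)=\sum_U\Phi_U(v,B;\xi_U)$ \cite{Hoeffding}. Here $U$ is a square-free product of at most $6R$ primes of $\cP$ not dividing $B$, the symbol $\xi_U$ denotes $(\xi_p)_{p\mid U}$, and $\Phi_U$ has mean zero in each of these variables. Call $s=(v,B,U,\xi_U)$ a \emph{state}, and put
\begin{equation*}
\phi(s)=(BU)^{-1/2}\Phi_U(v,B;\xi_U).
\end{equation*}
By orthogonality $\sum_s\phi(s)^2=1$. Define $\psi$ from $\Psi$ in the same way.

Both ends of a step are active with probability $1/(Dab)$. On this event, the lines at the primes of $a$ pass through $w$ and those at the primes of $b$ pass through $v$. When we average over the remaining lines, $\Phi_U\Psi_{U'}$ contributes only if $U$ and $U'$ have the same prime factors outside $ab$. So we define a \emph{transition} to be a pair of states
\begin{equation*}
s=(v,Db,Ta^*,\xi),\qquad s'=(w,Da,Tb^*,\xi'),
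\end{equation*}
whose vertices form a step, with $a^*\mid a$, $b^*\mid b$ and $\gcd(T,Dab)=1$. We require that $\xi$ and $\xi'$ agree at the primes of $T$, that $w$ lies on $\xi_p$ for $p\mid a^*$, and that $v$ lies on $\xi'_p$ for $p\mid b^*$. Then
\begin{equation}\label{transeq}
\E\langle\Phi,H_\xi\Psi\rangle=\sum_{s\to s'}H\big((v,Db),(w,Da)\big)\left(\frac{a^*b^*}{ab}\right)^{1/2}\phi(s)\psi(s').
\end{equation}

For any part of this sum, define its \emph{row sum} to be $\max_s\sum_{s'}|H|a^*/a$, and its \emph{column sum} to be $\max_{s'}\sum_s|H|b^*/b$. By Cauchy's inequality, that part is bounded by the geometric mean of the two.

Given $s$, there are $L^{O(1)}$ choices for $b$ and $a^*$. The sum of $a^*/a$ over the multiples $a\in\cA$ of $a^*$ is at most $1$. For fixed $a$ and $b$, the sum of $|\kappa|$ over $w$ is $O(Q^3)$ by \eqref{kappaeq}. Thus all row and column sums are $L^{O(1)}$, and we may discard any part for which one of them is $O(L^{-\infty})$. In particular, the weights $W$ allow us to discard all bad vertices. Four cases remain.

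\medskip\noindent\emph{Case 1: $a^*=b^*=1$.}
We may drop the condition $\gcd(a,b)=1$, since the added terms have row sum $O(L^{-\infty})$. The sum then splits into blocks, according to $T$, $\xi_T$, $D$ and the lattice $\Lambda=\Lambda(v,D)$. Each state occurs in $J^6$ blocks. A block equals
\begin{equation*}
\int_{\mathfrak m}\sum_{v,w\in\Lambda}e\!\left(\frac{\theta\det(v,w)}{D}\right)\sum_b\phi'(v,b)e(-\theta b)\sum_a\psi'(w,a)e(\theta a)\,\mathrm{d}\theta,
\end{equation*}
where $\phi'(v,b)=b^{-1/2}W(v,Db)\phi(v,Db,T,\xi_T)$ for states with a good vertex, $\phi'=0$ otherwise, and $\psi'$ is defined likewise.

In the basis of Lemma \ref{latlem} we have $\det(v,w)/D=\pm(v_1w_2-v_2w_1)$ and $|v_i|,|w_i|\leq X_i$, where $X_1X_2\ll Y$ and $1\leq X_i\leq Y^{0.51+o(1)}$. For $\theta\in\mathfrak m$, Dirichlet's theorem gives a reduced fraction $j/q$ with $Q<q\leq Y/Q$ and $|\theta-j/q|\leq q^{-2}$. By Vinogradov's bilinear estimate \cite[Chapter 13]{IK}, the matrix $(e(\theta v_1w_2))$ has squared norm
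\begin{equation*}
\ll(X_1X_2/q+X_1+X_2+q)L\ll YL/Q.
\end{equation*}
The matrix $(e(\theta\det(v,w)/D))$ is a submatrix of a tensor product of two such matrices, so its norm is $O(YL/Q)$. By Parseval's identity and Cauchy's inequality, Case 1 contributes $O(J^6L/Q)=O(1)$.

\medskip
In the other cases we may replace $\kappa(t)$ by $1_{t=0}$. Indeed, suppose by symmetry that $a^*>1$. Given $s$, $b$ and $a^*$, the primitive vector $w$ lies in a lattice of covolume $Da^*$, and so takes $O(Y/a^*)$ values. The error term in \eqref{kappaeq} therefore has row sum $O(L^{-\infty})$. From now on all steps are exact.

\medskip\noindent\emph{Case 2: $1<a^*<a$ or $1<b^*<b$.}
By Lemma \ref{steplem}(a), the row sum or the column sum is $O(L^{-\infty})$.

\medskip\noindent\emph{Case 3: $a^*=a$ and $b^*=b$.}
For a state $s=(v,B,U,\xi_U)$, let $n(s)$ count the exact steps from $(v,B)$ which add a divisor of $U$ and end on the corresponding lines of $\xi_U$. Lemma \ref{steplem}(b) gives $n(s)\leq6RJ$. This bounds both the row sum and the column sum, and $RJ\leq L^2\leq\sqrt{d_0}$.

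\medskip\noindent\emph{Case 4: $a^*=1$ and $b^*=b$, or the reverse.}
By symmetry we treat the first alternative. At most $n(s')$ of these transitions end at a given $s'$. Cauchy's inequality with the weight $n(s')$ therefore bounds their contribution by
\begin{equation}\label{case4eq}
\max_s\left(W(v,B)^2\sum_{s':\,s\to s'}\frac{n(s')}{a}\right)^{1/2}.
\end{equation}
One of the steps counted by $n(s')$ returns to $(v,B)$. These steps contribute at most $\deg(v,B)$ to the inner sum. Any other step adds one of the $L^{O(1)}$ divisors $\tilde b\in\cA$ of $Tb$, and ends on lines which are determined by $s$ and $b$. By Lemma \ref{steplem}(c), these steps contribute at most $Y^{-0.05+o(1)}$. Since $W^2\deg\leq d_0$, the quantity \eqref{case4eq} is $O(\sqrt{d_0})$.

\medskip
This proves \eqref{onestepeq}.\qed

\section{The bilinear estimate}\label{sectbil}
Call a sequence $\gamma$ supported on $(X,2X]$ \emph{balanced} if $\sum_{n\in I}\gamma_n\chi(n)=O(XL^{-\infty})$ for every interval $I$ and every character $\chi$ of modulus at most $Q$.

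\begin{proposition}\label{bilprop}
Suppose that $M\geq z/2$, $S\geq e^ZM$ and $NL^{-20}\leq MS\leq N$. Let $\alpha$ and $\beta$ be real sequences supported on $(M,2M]$ and $(S,2S]$, with $|\alpha|,|\beta|\leq\rho$, and suppose that one of them is balanced. Let $f=\alpha*\beta$ be their Dirichlet convolution, extended by zero to $\Z$. Then
\begin{equation*}
\Sigma:=\sum_{h\in\Z}\bigg|\sum_{a\in\cA}f(N-ah)\bigg|^2\ll YMSL^{-5.4}.
\end{equation*}
\end{proposition}

We expand the square as a sum over $a,b\in\cA$. Each $a$ shares a factor with $O(YL^{-\infty})$ values of $b$. Also $f(N)=0$, and so
\begin{equation*}
\sum_{a,h}f(N-ah)^2\leq\sum_{k\leq 4N,\,k\neq N}\tau(k)^2\tau(|N-k|)\ll NL^{O(1)},
\end{equation*}
where $\tau$ is the divisor function. We may therefore restrict to $\gcd(a,b)=1$. In that case $k=N-ah$ and $k'=N-bh$ for some $h$ if and only if $bk-ak'=(b-a)N$. Hence $\Sigma=\int_0^1T(\theta)\,\mathrm{d}\theta+O(YNL^{-\infty})$, where
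\begin{equation*}
T(\theta)=\sum_{\substack{a,b\in\cA\\\gcd(a,b)=1}}\ \sum_{t\in\Z}\ \sum_{bk-ak'=tN}f(k)f(k')e(\theta(t-b+a)).
\end{equation*}

\subsection{The major arcs}

\begin{lemma}\label{majlem}
For $\theta\in\mathfrak M$ we have $T(\theta)=O(Y^2NL^{-\infty})$.
\end{lemma}
\begin{proof}
Put $\|g\|_r^2=\sum_{c\bmod r}|\sum_{n\equiv c\,(r)}g(n)|^2$. Then $\||\alpha|*|\beta|\|_N^2\ll NL^{O(1)}$, and this also bounds the contribution of each pair $a,b$ to $T(\theta)$. Restoring the pairs with a common factor, we obtain
\begin{equation*}
T(\theta)=\|g_\theta\|_N^2+O(Y^2NL^{-\infty}),\qquad g_\theta(l)=\sum_{\substack{bmn=l\\b\in\cA}}\alpha_m\beta_n\,e\!\left(\frac{\theta l}{N}-\theta b\right).
\end{equation*}
Write $\theta=j/q+\theta'$ with $q\leq Q$ and $|\theta'|\leq Q/Y$, and fix a large $A$. Split $m$, $n$ and the six primes of $b$ into intervals of relative length $L^{-A}$, and split the primes into classes modulo $q$. On each of the resulting $L^{O_A(1)}$ cells, $e(\theta'l/N-\theta b)$ is constant up to an error $O(QL^{-A})$. These errors change $\|g_\theta\|_N$ by at most $YN^{1/2}L^{O(1)-A}$ in total. The remaining factor $e(jl/qN)$ has period $qN$.

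By the triangle and Cauchy inequalities, it now suffices to show for each cell that
\begin{equation}\label{chareq}
\frac{1}{\varphi(qN)}\sum_{\chi\bmod qN}\bigg|\sum_b\chi(b)\bigg|^2\bigg|\sum_{m,n}\alpha_m\beta_n\chi(mn)\bigg|^2=O(Y^2NL^{-\infty}).
\end{equation}
Here we used that $b$, $m$ and $n$ are coprime to $qN$.

Suppose that the conductor of $\chi$ does not divide $q$. Then $\chi\chi'$ is non-principal for every $\chi'$ modulo $q$. Applying \eqref{qrheq} to the large prime of $b$ gives $\sum_b\chi(b)=O(YL^{-\infty})$. The second factor in \eqref{chareq} has mean $O(NL^{O(1)})$ by orthogonality, so these characters are acceptable. There are at most $q$ other characters. For each of them the sum over $m,n$ is $O(NL^{-\infty})$, because $\alpha$ or $\beta$ is balanced. This proves \eqref{chareq}.
\end{proof}

As $\mathfrak M$ has measure $O(Q^3/Y)$, it remains to bound
\begin{equation}\label{mineq}
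\Sigma_{\mathfrak m}=\sum_{\substack{a,b\in\cA\\\gcd(a,b)=1}}\ \sum_{t\in\Z}\ \sum_{bnm'-an'm=tN}\kappa(t-b+a)\,\beta_n\alpha_m\,\beta_{n'}\alpha_{m'}.
\end{equation}

\subsection{Passing to lattices}
In a non-zero term of \eqref{mineq} we have $t\ll Y$, and $t\neq0$ because $b\nmid an'm$. A common prime factor of $n$ and $m$ would be at least $z$ and would divide $t$. Hence $\gcd(n,m)=1$, and likewise $\gcd(n',m')=1$.

We repeat each term once for every $D\in\cA_{J-1}$ coprime to $ab$. The number $K_0$ of such $D$ does not depend on $a$ and $b$. With $n_i=|\cP_i|$ we have
\begin{equation}\label{padeq}
\frac{|\cA_J|}{K_0}=\prod_{i=0}^5\binom{n_i}{J}\binom{n_i-2}{J-1}^{-1}=\prod_{i=0}^5\frac{n_i(n_i-1)}{J(n_i-J)}\ll\frac{Y}{J^6}.
\end{equation}
The vectors $(Dbn,m)$ and $(Dan',m')$ have determinant $DtN\neq0$. They are thus independent primitive vectors of the lattice
\begin{equation*}
\Lambda_c=\{(X_1,X_2)\in\Z^2:X_1\equiv cX_2\ (\mathrm{mod}\ N)\}
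\end{equation*}
for a unique reduced class $c$ modulo $N$. They lie in the rectangle $|X_1|\leq2\Delta S$, $|X_2|\leq2M$, where $\Delta=(64Y)^J$.

For each $c$ which occurs, Lemma \ref{latlem} lets us choose a basis $(x_1,y_1),(x_2,y_2)$ of $\Lambda_c$ inside this rectangle, with $\det(x,y)=N$. Then $\Lambda_c=\{(x\cdot v,y\cdot v):v\in\Z^2\}$. Apply the construction of Section \ref{sectmodel} to $x$ and $y$, with the lines
\begin{equation}\label{lineseq}
\xi_p=\{u:x\cdot u\equiv0\ (\mathrm{mod}\ p)\},
\end{equation}
and write $H_c$ for the resulting matrix $H_\xi$. A vertex $(v,B)$ is now active precisely when $(x\cdot v,y\cdot v)=(Bn,m)$ for integers $n$ and $m$. Set $F_c(v,B)=\beta_n\alpha_m/W(v,B)$ on active vertices, and $F_c=0$ elsewhere. Then
\begin{equation}\label{formeq}
K_0\Sigma_{\mathfrak m}=\sum_c\langle F_c,H_cF_c\rangle.
\end{equation}

\begin{lemma}\label{normlem}
We have $\sum_c\|F_c\|^2\ll|\cA_J|MS/Z^2$.
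\end{lemma}
\begin{proof}
Each triple $(B,n,m)$ occurs at most once. We treat the three terms of $W^{-2}$ separately. The first is acceptable since $\sum\alpha_m^2\ll M/Z$ and $\sum\beta_n^2\ll S/Z$ by the upper bound sieve.

For the second, an exact step from $(v,B)$ is determined by $a$, $b$ and $m'=y\cdot w$. It satisfies
\begin{equation*}
M<m'\leq2M,\qquad\rho(m')=1,\qquad bnm'\equiv(b-a)N\pmod m.
\end{equation*}
If $\rho(m)=1$, then $(b-a)N$ is coprime to $m$. So $a,b,m,m'$ confine $n$ to one class modulo $m$. Since $S/M\geq e^Z$, the upper bound sieve leaves $O(S/(MZ))$ values of $n$ with $\beta_n\neq0$. Therefore
\begin{equation*}
\sum\beta_n^2\alpha_m^2\deg(v,B)\ll|\cA_J|\,J^6\left(\frac MZ\right)^2\frac{S}{MZ}=d_0\,|\cA_J|\frac{MS}{Z^2}.
\end{equation*}

For the third, suppose that $F_c(v,B)\neq0$ and that $(v,B)$ is bad because of $u\in\Lambda(v,B/p)$. Let $c'\equiv pn/m\pmod N$. Then $(X_1,X_2)=(p\,x\cdot u/B,\,y\cdot u)$ is a non-zero vector of $\Lambda_{c'}$ with
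\begin{equation*}
|X_1|\leq2P_0SY^{-0.51}<N,\qquad|X_2|\leq MY^{-0.51}<N.
\end{equation*}
As $c'$ is reduced, $\gcd(X_1,N)=\gcd(X_2,N)=g$, say, and both coordinates are non-zero. Such a vector lies in at most $g$ of the lattices $\Lambda_{c'}$. So the number of possible $c'$ is
\begin{equation*}
\ll\sum_{g\mid N}g\cdot\frac{P_0MSY^{-1.02}}{g^2}\leq MSY^{-0.02+o(1)}.
\end{equation*}
By Lemma \ref{latlem}, each $\Lambda_{c'}$ contains $O(Y)$ of the primitive vectors $(pn,m)$. Such a vector determines $p$, $n$ and $m$, and $p$ divides $|\cA_J|Y^{-1+o(1)}$ elements of $\cA_J$. Hence at most $|\cA_J|MSY^{-0.02+o(1)}$ bad vertices occur. This is acceptable after multiplication by $Y^{1/100}$.
\end{proof}

\subsection{Comparison with the random model}
In the next proof $y$ is frozen, and only $x$ varies. This is why the condition $\rho(y\cdot v)=1$ could be built into the vertex set, and it is the source of the factor $1/Z$ in $d_0$.

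\begin{lemma}\label{complem}
The classes $c$ with $\|H_c\|>3C_0\sqrt{d_0}$ contribute $O(N)$ to the right-hand side of \eqref{formeq}.
\end{lemma}
\begin{proof}
Since $(c,1)\in\Lambda_c$, the vector $y$ is primitive. Fix a primitive $y$ with $|y|_\infty\leq2M$. The solutions of $\det(x,y)=N$ with $|x|_\infty\leq2\Delta S$ have the form $x=x^{(0)}+jy$, with $j$ in an interval. If there are any, then $|y|_\infty\geq N/(4\Delta S)$, so their number is $O(\Delta^2S/M)$.

For any such $x$ and any $B\in\cA_J$, the inequality $\|u\|_B\leq2$ implies $|u|_\infty\leq8\Delta$. Thus $|\cV|\leq\Delta^{O(1)}$. Moreover, $\cV$ and the set of good vertices are determined by $y$ and by $\Delta^{O(1)}$ linear inequalities in $j$. So the range of $j$ splits into $\Delta^{O(1)}$ intervals, on each of which the matrix $H$ is constant.

As $j$ runs modulo $p$, the line \eqref{lineseq} runs once through all lines other than $y\cdot u\equiv0$. Expand $\tr H_\xi^{2R}$ as a sum over closed walks. There are at most $Y^3$ steps from each vertex, so there are at most $|\cV|Y^{6R}$ walks, each with weight at most $1$ in absolute value. The set of $j$ for which all vertices of a given walk are active is either empty or a single residue class. Its density equals the probability of the same event in Proposition \ref{modelprop}.

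Counting each residue class with an error $O(1)$, and summing over the intervals and over $y$, we obtain
\begin{equation*}
\sum_c\|H_c\|^{2R}\leq\sum_{x,y}\tr H_\xi^{2R}\leq\Delta^{O(1)}\left(MS\big(C_0\sqrt{d_0}\big)^{2R}+M^2Y^{6R}\right).
\end{equation*}
Here $Y^{6R}\leq e^Z\leq S/M$, because $R\log Y\ll L^{1-12\eta}$. So there are at most $\Delta^{O(1)}9^{-R}N$ exceptional classes $c$. Each contributes at most $|\cV|^2$, as the weights $W$ cancel in \eqref{formeq}. Since $\log\Delta\ll L^{1-22\eta}=o(R)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bilprop}]
By \eqref{padeq}, \eqref{formeq} and Lemmas \ref{normlem} and \ref{complem},
\begin{equation*}
\Sigma_{\mathfrak m}\ll\frac{Y}{J^6}\sqrt{d_0}\,\frac{MS}{Z^2}+N\ll\frac{YMS}{J^3Z^{5/2}}\ll YMSL^{-5.5+98\eta}.
\end{equation*}
Together with Lemma \ref{majlem}, this proves the proposition.
\end{proof}

\section{The main results}\label{sectmain}
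We first prove a Hardy--Littlewood formula on average over the multipliers in a box. Put
\begin{equation*}
\mathcal R(\nu)=\sum_{p+\nu p'=N}\log p\log p'.
\end{equation*}

\begin{theorem}\label{multthm}
Let $k$ be fixed. Let $\cG$ be any set of positive integers $g\leq N^{1/10}$ with $\Omega(g)\leq k$, $\gcd(g,N)=1$ and $gN$ even. Then, for every box,
\begin{equation*}
\sum_{a\in\cA}\sum_{g\in\cG}\mathcal R(ag)=\big(1+O(L^{-\eta/2})\big)N\sum_{a\in\cA}\sum_{g\in\cG}\frac{\fS(agN)}{ag}+O_k(NL^{-1/6}).
\end{equation*}
\end{theorem}
\begin{proof}
Write $\nu=ag\leq N^{1/9}$, and note that $\fS(\nu N)\gg1$. Let $w_\nu(n)=\log p'$ if $n=N-\nu p'>0$, and let $w_\nu(n)=0$ otherwise. Since $\rho$ is completely multiplicative, $(\mu\rho)*(\rho\log)$ is $\rho$ times the von Mangoldt function. Hence
\begin{equation}\label{decompeq}
\mathcal R(\nu)=\sum_{d,l}\mu(d)\rho(d)\rho(l)(\log l)\,w_\nu(dl)+O(N^{1/2}L^2).
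\end{equation}

\emph{The terms with $d\leq N^{1/4}$.}
For $\gcd(r,\nu N)=1$ and $0\leq t\leq N$, the sum of $w_\nu(n)$ over the multiples $n\leq t$ of $r$ has main term $t/(\nu\varphi(r))$. By the Bombieri--Vinogradov theorem, the maximal errors have sum $O(NL^{-\infty}/\nu)$ over $r\leq N^{2/5}$. Apart from the $O(L)$ terms with $p'\mid N$, the support of $w_\nu$ is coprime to $\nu N$. So we may detect $\rho(l)=1$ by sifting the primes $p<z$ with $p\nmid\nu N$. The fundamental lemma with level $N^{1/10}$ does this with relative error $O(L^{-\infty})$ and density
\begin{equation*}
V_\nu=\prod_{p<z,\ p\nmid\nu N}\left(1-\frac{1}{p-1}\right).
\end{equation*}
As $d$ has no prime factor below $z$, we may replace $\varphi(d)$ by $d$ and drop the condition $\gcd(d,\nu)=1$ in the main term. By partial summation, the terms with $d\leq N^{1/4}$ contribute
\begin{equation*}
\frac{V_\nu}{\nu}\int_1^N\sum_{d\leq N^{1/4}}\frac{\mu(d)\rho(d)}{d}\log\frac td\,\mathrm{d}t+O\!\left(\frac{NL^{-\infty}}{\nu}\right).
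\end{equation*}
By Lemma \ref{mulem} we may extend the sum over $d$ to infinity. The Dirichlet series of $\mu\rho$ is $\zeta(s)^{-1}\prod_{p\mid NP(z)}(1-p^{-s})^{-1}$, so the complete sum equals $\prod_{p\mid NP(z)}(1-1/p)^{-1}$. Its product with $V_\nu$ is $\fS(\nu N)(1+O(L/z))$. This gives the main term of the theorem.

In the remaining terms of \eqref{decompeq}, $d>N^{1/4}$ and $l\geq z$. Split $d$ and $l$ into dyadic ranges. Let $(M,2M]$ be the lower and $(S,2S]$ the higher of the two ranges, so that $M\geq z/2$ and $MS\leq N$.

\emph{The ranges with $MS<NL^{-20}$.}
We have $\sum_{a,g}w_{ag}(n)\ll_kL$, because $N-n$ has at most $k+7$ prime factors whenever this sum is non-zero. So these ranges contribute $O_k(NL^{-17})$ in total.

\emph{The ranges with $MS\geq NL^{-20}$ and $S<e^ZM$.}
Here $M,S=N^{1/2+o(1)}$. For fixed $\nu$, the pairs $(d,l)$ lie in $\varphi(\nu)$ classes modulo $\nu$. In each class we sift by the primes $p\nmid\nu N$, removing the pairs with $p\mid dl$ if $p<z$, and those with $p\mid N-dl$ if $p<N^{1/100}$. These conditions are disjoint, with densities $(2p-1)/p^2$ and $(p-1)/p^2$. Each class modulo $\nu r$ contains $MS/(\nu r)^2+O(S)$ pairs, and the terms with $p'<N^{1/100}$ are negligible. So the upper bound sieve leaves
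\begin{equation*}
\ll\frac{MS(\log L)^3}{\nu L\log^2z}
\end{equation*}
pairs, each of weight at most $L^2$. The sum of $MS$ over these ranges is $O(NZ)$. They therefore contribute $O(NL^{-\eta}(\log L)^3/\nu)$ to $\mathcal R(\nu)$, which is acceptable.

\emph{The other ranges.}
Let $\gamma_h=\sum_{gp'=h,\,g\in\cG}\log p'$ for $h\leq N/Y$. Then $\gamma_h\ll_kL$ and $\sum_h\gamma_h\ll_k(N/Y)(\log L)^k$, so that $\sum_h\gamma_h^2\leq(N/Y)L^{1+o(1)}$. After summation over $a$ and $g$, one pair of ranges contributes
\begin{equation*}
L\sum_h\gamma_h\sum_{a\in\cA}(\alpha*\beta)(N-ah),
\end{equation*}
where $\alpha$ and $\beta$ are, in some order, the restrictions of $\mu(d)\rho(d)1_{d>N^{1/4}}$ and $\rho(l)(\log l)/L$. The first of these is balanced by Lemma \ref{mulem}. By Cauchy's inequality and Proposition \ref{bilprop}, the contribution is at most $(NMS)^{1/2}L^{-1.2+o(1)}$. The sum of $(MS)^{1/2}$ over all ranges is $O(N^{1/2}L)$, so the total is at most $NL^{-0.2+o(1)}$.
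\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{countthm}]
Let $N$ be even and $k\geq7$, and put $\ell=\log L$. Let $\cE_j$ be the set of products of $j$ distinct primes which lie in $(L,\exp(L/\ell)]$ and do not divide $N$. The reciprocals of these primes have sum $\ell+O(\log\ell)$, and those in any one $I_i$ have reciprocal sum $(\eta+o(1))\ell$. For $\nu\in\cE_{k-1}$ we have $\nu=N^{o(1)}$ and $\fS(\nu N)\sim\fS(N)$.

For each box, let $\cG$ consist of those $g\in\cE_{k-7}$ with no prime factor in any of the sets $I_i\cap(0,2P_i]$. Let $\cE'\subset\cE_{k-1}$ be the set of all products $ag$, over all boxes. Each $\nu\in\cE'$ arises only once, because the primes of $a$ are the least prime factors of $\nu$ in $I_0,\ldots,I_5$.

Conversely, let $\nu\in\cE_{k-1}$ have a prime factor in every $I_i$. Then $\nu\in\cE'$, unless one of its prime factors is within a factor $2$ of another one or of an endpoint of some $I_i$. These exceptions have reciprocal sum $O_k(\ell^{k-2})$. Hence
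\begin{equation*}
\sum_{\nu\in\cE_{k-1}}\frac1\nu\sim\frac{\ell^{k-1}}{(k-1)!},\qquad\sum_{\nu\in\cE'}\frac1\nu\sim\delta_k\frac{\ell^{k-1}}{(k-1)!},
\end{equation*}
where $\delta_k$ is the probability that $k-1$ independent uniform points of $[0,1]$ meet each of six given disjoint intervals of length $\eta$. Thus $\delta_k>0$ and $1-\delta_k\leq6(1-\eta)^{k-1}$.

Summing Theorem \ref{multthm} over the $O(L^{28\eta})$ boxes gives
\begin{equation*}
\sum_{\nu\in\cE'}\mathcal R(\nu)\sim\delta_kL^2H_k(N).
\end{equation*}
The terms with $\min(p,N-p)\leq N/L^3$ contribute $O_k(N/L)$. In the other terms, $\log p\log p'\sim L^2$ and $p'>\nu$. So there are $(\delta_k+o(1))H_k(N)$ primes $p$ such that $N-p=\nu p'$ with $\nu\in\cE'$ and $p'>\nu$. This proves the first assertion of Theorem \ref{mainthm} and the lower bound in Theorem \ref{countthm}.

For the upper bound we may suppose that $p\nmid N$ and $N-p>N/L^3$. Write $N-p=\nu p'$, where $p'$ is the largest prime factor. Then $\gcd(\nu,N)=1$, $\Omega(\nu)=k-1$ and $\nu\leq N^{1-1/k}$. By \cite[Theorem 3.12]{HR}, each such $\nu$ occurs
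\begin{equation*}
\ll\frac{\fS(N)N}{\varphi(\nu)\log^2(N/\nu)}
\end{equation*}
times, with an absolute implied constant. So the values $\nu\in\cE_{k-1}\setminus\cE'$ contribute at most $(C(1-\delta_k)+o(1))H_k(N)$. The sum of $1/\varphi(\nu)$ over the values $\nu\notin\cE_{k-1}$ is $O_k(\ell^{k-2}\log\ell)$, so they contribute $o(H_k(N))$. This completes the proof of Theorem \ref{countthm}.

Finally, let $N$ be odd and $k\geq8$. Take any box, and let $\cG$ consist of the numbers $2g$, where $g\in\cE_{k-8}$ has all its prime factors below $\exp(L^\eta)$. Then $\sum_{g\in\cG}1/g\gg1$ and $\sum_{a\in\cA}1/a\gg L^{-28\eta}$. So the sum in Theorem \ref{multthm} is $\gg NL^{-28\eta}$. The terms with $p'\leq N^{1/2}$ are negligible, and any other term gives the required representation.
\end{proof}

\section{Possible improvements}\label{sectimp}

\subsection{Fewer prime factors}
Suppose that $a$ had $K$ prime factors instead of six, and that the square-root bound of Proposition \ref{modelprop} still held. Up to a factor $L^{O(\eta)}$, the last error term in Theorem \ref{multthm} would be $NL^{(5-K)/4}$. Thus $k=7$ is the least value which this argument can give, and $k=6$ lies exactly on the boundary.

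The main remaining loss is that the longer variable and the prime $p'$ lie in sparse sets which the vertex set ignores. To exploit their sparsity, one would have to sift along walks of length almost $\log N$. The cases $k=1$ and $k=2$ appear to need a different idea.

\subsection{An asymptotic formula}
The numbers $\delta_k$ come from our choice of the intervals $I_i$, which we have not optimised. To prove $r_k(N)\sim H_k(N)$ for a fixed $k$, one would also have to treat multipliers whose prime factors all exceed $\exp(L^{1-\varepsilon})$. For these there is room for fewer than $L^\varepsilon$ padding primes, which is not enough for our method.

\subsection{An explicit threshold}
We save only a small power of $\log N$. Any threshold computed from this proof would therefore lie far beyond the range of numerical verification. A version of Theorem \ref{mainthm} covering small $N$, in the spirit of \cite{JS,LS}, would need a much stronger form of Proposition \ref{bilprop}.

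\end{document}
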